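\documentclass[oneside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{On the terminal singularities of codimension one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and motivation}

This paper concerns holomorphic first integrals of codimension one
foliations on singular spaces, and the description of their terminal
singularities in every dimension. Start with a germ of integrable
$1$-form $\omega$ on $(\C^n,0)$. If its zeros have codimension at least
three, Malgrange \cite{Ma} proves that
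\[
\omega=g\,df,
\]
with $f$, $g$ holomorphic and $g$ a unit. On a normal germ $(X,x)$, first
integrals may fail to exist even when the space and the foliation are
regular outside $x$. There are two standard examples (compare \cite{CLN}):
\begin{enumerate}
\item $X$ is the cone $z_1z_2=z_3z_4$, foliated by the levels of $z_1/z_3$.
\item $X$ is a normal cone over an abelian surface, and $\omega$ is the
pull-back of a non-zero translation invariant form.
\end{enumerate}
In both, every leaf accumulates at the vertex.

Positive results are of two kinds. The first kind imposes conditions on
$X$. Cerveau and Lins Neto \cite{CLN} extend Malgrange's theorem under
cohomological and extension hypotheses, which hold for complete
intersections with singular set of codimension at least four. Cascini and
Spicer \cite[Theorem 4.7]{CS2} have recently deduced a version for rational
singularities that are smooth in codimension two. Other criteria, for
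surfaces and for certain quotient singularities, are in \cite{LS}.

The second kind imposes conditions on the discrepancies of the foliation.
The mildest class, from the point of view of birational geometry, is that of
\emph{terminal} singularities. On a surface they are cyclic quotients of
regular foliations, by McQuillan \cite{Mc}. In dimension three, Spicer
\cite{Sp} finds a first integral when $X$ is log terminal. Spicer and Svaldi
\cite{SS} do so for any normal threefold, and show that a finite cover of
the foliation is a smoothing of a Du Val singularity. They also find first
integrals for isolated canonical singularities of foliations on isolated
$\Q$-factorial threefold singularities. Their proof rests on Cano's
reduction of singularities \cite{Ca} and on the foliated minimal model
program \cite{CS1}, both in dimension three.

Here we solve the problem for terminal singularities in arbitrary
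dimension, assuming only that $X$ is normal. The main result (Theorem
\ref{main}) says: \emph{a terminal codimension one foliation has a
holomorphic first integral, and its ambient space is klt. After two cyclic
covers, it is given by a function on a Gorenstein terminal singularity whose
zero fibre has canonical singularities. Conversely, every such function
defines a terminal foliation.}

On the way we prove Malgrange's theorem for $1$-forms on Cohen--Macaulay
germs, rational or not, with at worst quotient singularities in codimension
two (Theorem \ref{frob}). We also extend the result of \cite{SS} on
canonical singularities to all dimensions and to non-isolated singularities.
There, $\Q$-factoriality is replaced by either of two conditions: $X$ is
$\Q$-Gorenstein, or $X$ is of klt type (Theorem \ref{klt}).

We never reduce the singularities of the foliation. The main difficulty is
that nothing is known beforehand about $X$, not even that $K_X$ is
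$\Q$-Cartier. We compare $X$ with its canonical modification. The
Bogomolov--Sommese theorem shows that this modification contracts no
divisor, and Bott's connection shows that it contracts no curve.

Section 2 recalls the definitions and the results that we quote. Section 3
studies $1$-forms along the exceptional divisor of a resolution. First
integrals are constructed in Section 4, and the terminal singularities are
classified in Section 5.

Throughout, $(X,x)$ is a normal complex analytic germ of dimension
$n\geq2$, and $X$ is a small contractible Stein representative, shrunk
whenever necessary. We write $\Omega_X^{[p]}$ for the coherent reflexive
sheaf of holomorphic $p$-forms on $X_{\reg}$. A \emph{modification} is a
projective bimeromorphic morphism from a normal space. It is \emph{small} if
it contracts no divisor. For singularities of spaces and pairs we follow
\cite{KM}. We say that $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for
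some effective $\Q$-divisor $\Delta$.

\section{Singularities of foliations on normal spaces}

A codimension one foliation $\F$ is given by a saturated rank one subsheaf
$N_\F^*\subset\Omega_X^{[1]}$ whose sections satisfy
$\omega\wedge d\omega=0$. Its canonical class is defined by
$K_X=K_\F+N_\F^*$. A \emph{first integral} is a non-constant
$f\in\OO_{X,x}$ that is constant on the leaves.

Suppose that $K_\F$ is $\Q$-Cartier. For a modification $\pi:Y\to X$, with
induced foliation $\F_Y$, write
\[
K_{\F_Y}=\pi^*K_\F+\sum a(E,\F)E,
\]
the sum being over the exceptional prime divisors. The germ $\F$ is
\emph{terminal} (resp.\ \emph{canonical}) if $a(E,\F)>0$ (resp.\ $\geq0$)
for every such $\pi$ and every $E$ whose centre $\pi(E)$ contains $x$. We
put $\eps(E)=0$ if $E$ is invariant and $\eps(E)=1$ otherwise. If $N_\F^*$
is generated by a form $\omega$, the definitions give
\begin{equation}\label{disc}
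a(E,\F)=a(E,X)-\ord_E(\pi^*\omega).
\end{equation}

We say that $\F$ is \emph{orbifold regular} at $p$ if
$(X,p)\cong(\C^n,0)/\Gamma$, where the finite group $\Gamma$ acts freely in
codimension one, and $\F$ lifts to a regular foliation. We say that $\F$ is
\emph{regular in codimension two} if it is orbifold regular outside an
analytic set of codimension at least three.

A $\Q$-Cartier Weil divisor becomes trivial on its index one cover
$\rho:(X',x')\to(X,x)$, which is cyclic and \'etale in codimension one. Let
$\F'$ be the induced foliation. A divisor $E'$ over $X'$ lies above a
divisor $E$ over $X$, with some ramification index $r$, and the ramification
formula reads
\[
a(E',\F')+\eps(E)=r\bigl(a(E,\F)+\eps(E)\bigr).
\]
So $\F'$ is terminal, or canonical, when $\F$ is. These covers also preserve
regularity in codimension two and the property of being of klt type. The
norm of a first integral of $\F'$ vanishing at $x'$ is a first integral of
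$\F$.

We shall use the following known results.

\begin{enumerate}
\item[(R)] \emph{Resolution} \cite{BM}. Call a resolution $\pi:Y\to X$
\emph{good} if its exceptional set is a simple normal crossing divisor
$E=\sum E_j$ and some divisor $H=-\sum h_jE_j$, with all $h_j>0$, is
$\pi$-ample. Log resolutions obtained by blowing up centres that lie over a
set of codimension at least two are good. There is a functorial log
resolution, which is an isomorphism over $X_{\reg}$. Local vector fields
lift holomorphically to it, because their flows do (see
\cite[Section 4]{GKK}).

\item[(M)] \emph{Canonical models} (\cite{BCHM}; for analytic spaces,
\cite[Theorems 1.8, 1.16, 1.24]{Fu}). Every $X$ has a \emph{canonical
modification} $\varphi:W\to X$. It is an isomorphism over $X_{\reg}$, the
space $W$ has canonical singularities, and $K_W$ is $\varphi$-ample. If $X$
is of klt type, there is also a small modification $W\to X$ with $W$ klt and
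$K_W$ relatively ample, namely the relative log canonical model of a small
$\Q$-factorialization.

\item[(V)] \emph{Vanishing.} Singularities of klt type are rational and
Cohen--Macaulay, and on a Cohen--Macaulay space the sheaf $\OO(K_X)$ has
depth $n$ at every point \cite[Chapter 5]{KM}. For a projective resolution,
$R^1\pi_*\OO(K_Y)=0$ (Grauert--Riemenschneider). If a coherent sheaf
$\mathcal G$ on an $n$-dimensional space $W$ has depth $n$ everywhere, and
$Z$ is analytic of codimension at least three, then
$H^1(W,\mathcal G)\cong H^1(W\setminus Z,\mathcal G)$ \cite{Sc}.

\item[(E)] \emph{Extension} \cite[Corollary 1.8]{KS}. On a complex space
with rational singularities, holomorphic forms on the regular part extend
holomorphically to any resolution.

\item[(B)] \emph{Bogomolov--Sommese} \cite[Corollary 6.9]{EV}. Let $T$ be a
projective manifold and $B$ a simple normal crossing divisor. A line bundle
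with a non-zero morphism to $\Omega_T^1(\log B)$ has Iitaka dimension at
most one.

\item[(C1)] \emph{Mattei--Moussu} \cite[Th\'eor\`eme A]{MM}. Let $f$, with
$f(0)=0$, be a formal first integral of a holomorphic integrable $1$-form on
$(\C^n,0)$. If $f$ is not a power, there is a formal diffeomorphism $\ell$
of $(\C,0)$ such that $\ell\circ f$ converges.

\item[(C2)] \emph{Gabrielov} \cite{Ga,BCR}. Let $\pi:(\C^n,0)\to(X,x)$ be
holomorphic of generic rank $n$. If $f\in\widehat\OO_{X,x}$ and $\pi^*f$
converges, then $f\in\OO_{X,x}$.
\end{enumerate}

\section{Differential forms and topology of the divisor}

Let $\pi:Y\to X$ be a good resolution, with $E_j$ and $H$ as in (R). By a
\emph{general fibre} of $E_j$ we mean a connected component of the fibre of
$E_j\to\pi(E_j)$ over a general point. The next statement bounds the
positivity of a sheaf of logarithmic $1$-forms.

\begin{prop}\label{bound}
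Let $L$ be a line bundle on $Y$ with a morphism $L\to\Omega_Y^1(\log E)$
that does not vanish identically along any $E_j$. Suppose that
\[
L\sim_\Q P-\sum m_jE_j,
\]
where $P$ is $\pi$-nef, and that $m_j\leq0$ whenever $\pi(E_j)$ has
codimension two. Then:
\begin{enumerate}
\item $m_j\leq0$ for every $j$.
\item If $m_j=0$ and $\pi(E_j)$ has codimension at least three, $P$ is not
big on a general fibre of $E_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $d=\dim\pi(E_j)\leq n-3$, and let $T$ be a general fibre of
$E_j$. By generic smoothness, applied to all the strata of $E$, it is a
projective manifold of dimension at least two, and $B=(E-E_j)|_T$ has simple
normal crossings. Put $\mathcal G=\Omega^1_{E_j}(\log(E-E_j))|_T$. There are
exact sequences
\begin{gather*}
0\to\mathcal G\to\Omega_Y^1(\log E)|_T\to\OO_T\to0,\\
0\to\OO_T^{\oplus d}\to\mathcal G\to\Omega_T^1(\log B)\to0.
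\end{gather*}
The given morphism is non-zero on $T$. Hence $L|_T$ has a non-zero morphism
either to $\OO_T$ or to $\Omega_T^1(\log B)$. In both cases, using (B) in
the second, $L|_T$ is not big.

Let $s=\max m_i/h_i$, attained at $i=j$, and suppose that $s>0$. Then
$m_j>0$, so $\pi(E_j)$ has codimension at least three. We have
\[
L\sim_\Q P+sH+\sum_{i\neq j}(sh_i-m_i)E_i.
\]
On a general fibre $T$ of $E_j$, the three terms are respectively nef, ample
and effective. So $L|_T$ is big, which is impossible. This proves (1). In
the situation of (2), $L|_T$ is then the sum of $P|_T$ and an effective
$\Q$-divisor, so $P|_T$ cannot be big.
\end{proof}

A first consequence is an extension property. When $\Sing X$ has codimension
at least three it is Flenner's theorem \cite{Fl}. We include a proof of the
variant that we need.

\begin{prop}\label{ext}
Suppose that $X$ has rational singularities outside an analytic set of
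codimension at least three. Then every $\alpha\in H^0(X,\Omega_X^{[1]})$
extends holomorphically to $Y$.
\end{prop}

\begin{proof}
Assume $\alpha\neq0$. Since $\Omega_X^{[1]}/\pi_*\Omega_Y^1$ is a coherent
torsion sheaf, $\alpha$ is meromorphic on $Y$. Let $m_j\in\Z$ be its order
of pole along $E_j$ as a section of $\Omega_Y^1(\log E)$. By (E),
$m_j\leq0$ if $\pi(E_j)$ has codimension two. Proposition \ref{bound}, with
$P=0$ and $L=\OO(-\sum m_jE_j)$, shows that $\alpha$ is logarithmic.

Let $r_j\in\OO(E_j)$ be its residues, and suppose that they are not all
zero. Among the centres of the divisors with $r_j\neq0$, choose one, $Z$, of
maximal dimension $d$. Near a general point $z\in Z$, every divisor with
non-zero residue has centre $Z$. Cut $Y$ by a general level set of $d$
functions that restrict to coordinates on $Z$; we may take $z$ on this
level. Then cut by $n-d-2$ general relatively very ample divisors.

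We get a smooth surface $S$ transverse to the strata of $E$. The curves
$C_k$ along which $\alpha|_S$ has non-zero residue are contracted to $z$,
and there is at least one of them. They are compact, so these residues are
constants $c_k$. The residue sequence shows that
$\sum c_k\,c_1(\OO_S(C_k))$ vanishes in $H^1(S,\Omega_S^1)$. Therefore
$\sum_k c_k\,C_k\cdot C_l=0$ for every $l$. This is impossible, since the
matrix $(C_k\cdot C_l)$ is negative definite.
\end{proof}

By blowing up $x$ first, we may arrange that $D=\pi^{-1}(x)$, with its
reduced structure, is a union of components of $E$.

\begin{prop}\label{fibre}
Suppose that $D$ is a divisor, and that $X$ is Cohen--Macaulay with rational
singularities outside an analytic set $Z$ of codimension at least three.
Then $H^1(D,\C)=0$, and every holomorphic $1$-form on $Y$ is a section of
$\Omega_Y^1(\log D)(-D)$.
\end{prop}

\begin{proof}
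Let $V$ be a small contractible Stein neighbourhood of $x$, and put
$\widetilde U=\pi^{-1}(V\setminus Z)$. By rationality and (V),
\[
H^1(\widetilde U,\OO)=H^1(V\setminus Z,\OO)=0.
\]
A unit on $\widetilde U$ comes from a unit on $V$, by normality, and so has
a logarithm. The exponential sequence gives $H^1(\widetilde U,\Z)=0$. Since
$\pi^{-1}(V)$ is a manifold, its fundamental group is a quotient of that of
$\widetilde U$. Hence $H^1(\pi^{-1}(V),\Z)=0$. Passing to the limit over
$V$, we get $H^1(D,\Z)=0$, and so $H^1(D,\C)=0$.

Let $\alpha$ be a holomorphic $1$-form on $Y$. Its pull-back to each
component of $D$ is closed, because the component is projective. In
coordinates where $D=\{y_1\cdots y_r=0\}$, integration of $\alpha$ along
rays from the origin gives a function that is a primitive on all the
branches of $D$ at once. On $D$, two such primitives differ by a locally
constant function. As $H^1(D,\C)=0$, they can be adjusted to give a global
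primitive, which is constant on each compact component. So $\alpha$ pulls
back to zero on every component of $D$, which is the last assertion.
\end{proof}

\section{Construction of a first integral}

As in \cite{Ma}, we start from a Godbillon--Vey sequence. Its construction
on a singular space from the vanishing of $H^1(\OO)$ is in \cite{CLN}, and
its use on a resolution is in \cite{SS}. For rational singularities that are
smooth in codimension two, the following result is essentially
\cite[Theorem 4.7]{CS2}.

\begin{teo}\label{frob}
Let $X$ be Cohen--Macaulay, and let $\F$ be regular in codimension two. If
$N_\F^*$ is generated by a form $\omega$, there are $f,g\in\OO_{X,x}$, with
$f(x)=0$ and $g(x)\neq0$, such that $\omega=g\,df$.
\end{teo}

\begin{proof}
Let $Z$ be an analytic set of codimension at least three such that $\F$ is
orbifold regular on $U=X\setminus Z$.

\medskip\noindent\textbf{Step 1. The Godbillon--Vey sequence.}
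In the orbifold charts of $U$, the form $\omega$ is invariant and nowhere
zero. Taking invariants in the Koszul complex, we see that
\[
0\to\OO_U\xrightarrow{\omega}\Omega_U^{[1]}
\xrightarrow{\omega\wedge}\Omega_U^{[2]}
\xrightarrow{\omega\wedge}\Omega_U^{[3]}
\]
is exact. By (V), $H^1(U,\OO)=0$. So every reflexive $2$-form $\eta$ on $X$
with $\omega\wedge\eta=0$ can be written $\omega\wedge\beta$, with
$\beta\in H^0(X,\Omega_X^{[1]})$.

Let $t$ be a formal parameter. A prime denotes $\partial/\partial t$, and
$d$ does not act on $t$. We claim that there is a series
$\alpha=\sum_{k\geq0}\alpha_kt^k$, with
$\alpha_k\in H^0(X,\Omega_X^{[1]})$ and $\alpha_0=\omega$, such that
\begin{equation}\label{flat}
R:=d\alpha+\alpha\wedge\alpha'=0.
\end{equation}
Suppose that $\alpha_0+\dots+\alpha_kt^k$ gives $R=t^k\eta+O(t^{k+1})$. If
$k=0$, then $\omega\wedge\eta=0$ by integrability. If $k\geq1$, the same
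equality follows by taking the coefficient of $t^{k-1}$ in the identity
\[
dR+\alpha\wedge R'-R\wedge\alpha'=0.
\]
Choose $\alpha_{k+1}$ with $\eta=-(k+1)\,\omega\wedge\alpha_{k+1}$. Adding
$\alpha_{k+1}t^{k+1}$ makes $R=O(t^{k+1})$, and the claim follows by
induction.

\medskip\noindent\textbf{Step 2. Formal integration along the divisor.}
Take a good resolution on which $D=\pi^{-1}(x)$ is a divisor. Put
\[
I=\OO_Y(-D),\qquad \K_m^p=I^m\,\Omega_Y^p(\log D),
\]
and regard these as sheaves on $D$. By Propositions \ref{ext} and
\ref{fibre}, every $\alpha_k$ is a section of $\K_1^1$.

For $m\geq1$ the complex $(\K_m^\bullet,d)$ is exact, also in degree zero.
Indeed, take coordinates adapted to $D$ and centred at a point of $D$.
Contraction with the radial vector field preserves the complex. The
corresponding Lie derivative multiplies each monomial form by a positive
integer, so it is invertible, and Cartan's formula gives exactness.
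Consequently, the quotient complexes $\K_1^\bullet/\K_m^\bullet$ are exact.

We construct compatible series $F^{(m)}\in t+H^0(D,I/I^m)[[t]]$ satisfying
\begin{equation}\label{iter}
dF^{(m)}+\alpha\,(F^{(m)})'\equiv0\pmod{\K_m^1}.
\end{equation}
Start with $F^{(1)}=t$. Given $F=F^{(m)}$, the coefficients of
$\theta=\alpha F'$ are well defined sections of $\K_1^1/\K_{m+1}^1$.
Differentiating (\ref{iter}) with respect to $t$ and using (\ref{flat}), we
find
\[
d\theta=F'\,d\alpha-\alpha\wedge dF'
\equiv F'(d\alpha+\alpha\wedge\alpha')=0\pmod{\K_{m+1}^2}.
\]
By exactness, $d$ is an isomorphism from $I/I^{m+1}$ onto the sheaf of
closed sections of $\K_1^1/\K_{m+1}^1$. So there is a unique
$G\in H^0(D,I/I^{m+1})[[t]]$ with $dG=-\theta$. Put $F^{(m+1)}=t+G$. Since
$d$ is injective on $I/I^m$, we have $F^{(m+1)}\equiv F^{(m)}\pmod{I^m}$.
This gives (\ref{iter}) for $m+1$.

By Grauert's theorem on formal functions,
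$\varprojlim H^0(D,\OO_Y/I^m)=\widehat\OO_{X,x}$. Write the limit of the
$F^{(m)}$ as $-\hat f+\hat u\,t+\cdots$. Then
$\hat f,\hat u\in\widehat\OO_{X,x}$ satisfy $\hat f(x)=0$ and
$\hat u(x)=1$, and in the formal completion of $Y$ at any point of $D$,
\begin{equation}\label{formal}
d(\pi^*\hat f)=\pi^*\hat u\cdot\pi^*\omega .
\end{equation}

\medskip\noindent\textbf{Step 3. Convergence.}
The formal hypersurface $\hat f=0$ has dimension $n-1$, while $\pi(E)$ has
dimension at most $n-2$. So there is a formal arc at $x$ that lies in the
former and not in the latter. Since $\pi$ is projective, it lifts to a
formal arc centred at some $y\in D$. Let $p$ be an irreducible factor of
$\pi^*\hat f$ in $\widehat\OO_{Y,y}$ that vanishes on the lifted arc. It is
not an equation of a component of $E$.

The divisorial zeros of $\pi^*\omega$ lie in $E$, so $p$ does not divide
$\pi^*\omega$. By (\ref{formal}), $p^2$ does not divide $\pi^*\hat f$. Thus
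$\pi^*\hat f$ is not a power at $y$, and (C1) gives a formal diffeomorphism
$\ell$ such that $\ell\circ\pi^*\hat f$ converges there. Put
\[
f=\ell(\hat f),\qquad u=\ell'(\hat f)\,\hat u,
\]
where $\ell'$ is the derivative of $\ell$. Then
$d(\pi^*f)=\pi^*u\cdot\pi^*\omega$ at $y$. The formal series $\pi^*u$ is a
quotient of convergent ones, so it converges too. By (C2), $f$ and $u$ are
holomorphic on $(X,x)$. The identity $df=u\,\omega$ holds on an open set,
hence everywhere, and we take $g=1/u$.
\end{proof}

The conormal sheaf need not be generated by one form, even on a cover. The
next proposition will remove this difficulty when $K_\F$ is trivial, that
is, when $N_\F^*\cong\OO(K_X)$. It uses Bott's connection \cite{Bo}. The
depth of the conormal sheaf was exploited in a related setting by Druel
\cite[Section 5]{Dr}.

\begin{prop}\label{bott}
Suppose that $K_\F$ is trivial. Let $\varphi:W\to X$ be a small
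modification, with $W$ klt and $K_W$ $\varphi$-ample. Let $U$ be the
complement of an analytic set of codimension at least two, either in $X$ or
in $W$. If the foliation is orbifold regular on $U$ and
$H^1(U,\OO(K_U))=0$, then $\varphi$ is an isomorphism.
\end{prop}

\begin{proof}
Write $N^*$ for the conormal sheaf on $U$. Call a holomorphic connection
$\nabla$ on $N^*$, defined over the regular part of an open subset of $U$,
\emph{basic} if the exterior product $\Omega^1\otimes N^*\to\Omega^2$ sends
$\nabla\omega$ to $d\omega$ for every local section $\omega$. Basic
connections exist locally: in an orbifold chart, take a generator $dz$,
declare it horizontal, and average the resulting connection over the group.
Two of them differ by a form $\beta$ with $\beta\wedge\omega=0$, that is, by
a section of $N^*\cong\OO(K_U)$. The vanishing hypothesis therefore gives a
holomorphic connection on $\OO(K_U)$ over $U_{\reg}$.

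Choose $m>0$ such that $M=\OO(mK_W)$ is a line bundle. As $\varphi$ is
small, $M$ has a holomorphic connection outside a subset of $W$ of
codimension at least two. In local trivializations of $M$, the connection
forms are sections of $\Omega_W^{[1]}$. By (E) they extend to a resolution
of $W$. The pull-back of $M$ thus has a holomorphic connection, and so has
degree zero on every compact curve. Hence $K_W\cdot C=0$ for every curve $C$
contracted by $\varphi$. By ampleness there is no such curve. So $\varphi$
is finite, and it is an isomorphism because $X$ is normal.
\end{proof}

\begin{teo}\label{klt}
Let $\F$ be regular in codimension two. Then $\F$ has a holomorphic first
integral in each of the following cases:
\begin{enumerate}
\item $X$ is of klt type and $N_\F^*$ is $\Q$-Cartier.
\item $X$ is of klt type and $K_\F$ is $\Q$-Cartier.
\item $\F$ is canonical and $K_X$ is $\Q$-Cartier.
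\end{enumerate}
\end{teo}

\begin{proof}
In case (1), the index one cover of $N_\F^*$ is of klt type, hence
Cohen--Macaulay. Apply Theorem \ref{frob} and take the norm.

In case (2), pass to a cover on which $K_\F$ is trivial. Let $Z$ be an
analytic set of codimension at least three outside which $\F$ is orbifold
regular. By (V), $H^1(X\setminus Z,\OO(K_X))=0$. Proposition \ref{bott}
shows that the small modification given by (M) is an isomorphism. So
$N_\F^*\cong\OO(K_X)$ is $\Q$-Cartier, and we are in case (1).

In case (3), pass to a cover on which $K_\F$ and $K_X$ are both trivial, and
let $\omega$ generate $N_\F^*$. By Proposition \ref{ext}, $\omega$ is
holomorphic on a good resolution. Formula (\ref{disc}) gives
$a(E_j,X)\geq a(E_j,\F)\geq0$. So $X$ is canonical, and we are again in case
(1).
\end{proof}

The first example of the introduction is of klt type, so the $\Q$-Cartier
hypotheses in (1) and (2) cannot be omitted. In the second example, $K_X$
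and $N_\F^*$ are trivial. So the Cohen--Macaulay hypothesis cannot be
omitted from Theorem \ref{frob}, nor the hypothesis on $\F$ from (3). We do
not decide whether the hypothesis on $K_X$ is needed in (3). For terminal
foliations it is not, as we now show.

\section{Classification of the terminal singularities}

From now on, $X$ is only assumed to be normal. We begin with the behaviour
in codimension two, which for $n=2$ is contained in \cite{Mc}.

\begin{prop}\label{two}
Let $\F$ be terminal, with $K_\F$ trivial, and let $W\to X$ be a small
modification, possibly the identity. Outside an analytic set of codimension
at least three, $W$ is smooth and $\F_W$ is regular.
\end{prop}

\begin{proof}
The class $K_{\F_W}$ is trivial, and the exceptional divisors over $W$ have
the same discrepancies for $\F_W$ as for $\F$. These are positive integers.

Suppose that the singular set of $\F_W$ has a component of codimension two
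that meets $W_{\reg}$. Blow it up and normalize. Formula (\ref{disc}), at a
general point of the component, gives a divisor with discrepancy
$1-\ord_E(\pi^*\omega)\leq0$. This is impossible.

Suppose now that $\Sing W$ has a component $Z$ of codimension two. Let
$\pi:Y\to W$ be the functorial resolution, put $A=\sum a(E_j,\F)E_j$, and
let $\sigma$ be the canonical section of $\OO(A)$. A trivialization of
$K_{\F_W}$ gives an $(n-1)$-vector field $v$ on $W_{\reg}$ that defines the
foliation. Under the identification
$\bigwedge^{n-1}T_Y=\Omega_Y^1(-K_Y)$, the section
\[
w=\sigma v\in H^0\bigl(Y,\Omega_Y^1\otimes\OO(A-K_Y)\bigr)
\]
defines $\F_Y$ and has no divisorial zeros.

Near a general point of $Z$, choose functions $t_1,\dots,t_{n-2}$ on $W$
that restrict to coordinates on $Z$, and write
$dt=dt_1\wedge\dots\wedge dt_{n-2}$. The contraction of $v$ with $dt$ is a
vector field on $W_{\reg}$, hence on $W$. By (R), it lifts holomorphically
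to $Y$. Up to sign, this lift corresponds to $\sigma^{-1}w\wedge dt$. As all
the coefficients of $A$ are positive, $w\wedge dt$ vanishes along the
exceptional divisor.

Take $z\in Z$ general. Let $S$ be the surface $t=t(z)$ in $W$, and let
$\widetilde S=\pi^{-1}(S)$. Along $\pi^{-1}(z)$, the map $t\circ\pi$ is a
submersion on every stratum of the exceptional divisor. So $\widetilde S$ is
smooth and transverse to these strata. On each curve $C\subset\pi^{-1}(z)$
we may then write
\[
w|_C=\sum_i u_i\,dt_i,\qquad u_i\in H^0\bigl(C,\OO(A-K_Y)|_C\bigr).
\]
Since $z$ is general, $w|_C$ is not identically zero. If $n=2$, this is
already a contradiction. Otherwise we obtain
\begin{equation}\label{nef}
(A-K_{\widetilde S})\cdot C=(A-K_Y)\cdot C\geq0.
\end{equation}

A normal space is Cohen--Macaulay outside a set of codimension at least
three. So $W$ and $S$ are Cohen--Macaulay at $z$. As $S$ is smooth outside
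$z$, it is normal. Write $K_{\widetilde S}\equiv\sum d_CC$ numerically over
$S$. By (\ref{nef}) and the negativity lemma, each $d_C$ is at least the
coefficient of $C$ in $A|_{\widetilde S}$, and so is positive. But the
curves in the minimal resolution of a singular normal surface have
$d_C\leq0$. Hence $S$ is smooth at $z$. Since $S$ is cut out by $n-2$
functions, $W$ is smooth at $z$ too, a contradiction.
\end{proof}

The essential step is the following control of the ambient space.

\begin{prop}\label{ambient}
If $\F$ is terminal and $K_\F$ is trivial, then $K_X$ is $\Q$-Cartier and
$X$ has canonical singularities.
\end{prop}

\begin{proof}
Let $\varphi:W\to X$ be the canonical modification. We must show that it is
an isomorphism. By resolving $X$ and then eliminating indeterminacies, we
get a good resolution $\pi:Y\to X$ that is an isomorphism over $X_{\reg}$
and factors through a morphism $\psi:Y\to W$. By Proposition \ref{two}, all
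the centres $\pi(E_j)$ have codimension at least three. Write
\[
K_{\F_Y}=\sum a_jE_j,\qquad K_Y=\psi^*K_W+\sum b_jE_j,
\qquad\eps_j=\eps(E_j).
\]
Here $a_j\geq1$ for every $j$.

Let $\omega$ be a local generator of $N^*_{\F_Y}$, and let $y_j=0$ be an
equation of $E_j$. If $E_j$ is invariant, then $\omega/y_j$ is logarithmic
with non-zero residue. If it is not invariant, then $\omega$ has non-zero
pull-back to $E_j$. So the line bundle
\[
L=N^*_{\F_Y}\otimes\OO\Bigl(\sum(1-\eps_j)E_j\Bigr)
\]
has a morphism to $\Omega_Y^1(\log E)$ that does not vanish identically
along any $E_j$. Moreover,
\[
L\sim_\Q\psi^*K_W-\sum m_jE_j,\qquad m_j=a_j+\eps_j-1-b_j.
\]
Proposition \ref{bound}, with $P=\psi^*K_W$, gives $m_j\leq0$ for every $j$.

Suppose that $\varphi$ contracts a divisor, and let $E_j$ be its strict
transform. Then $b_j=0$, so $m_j\geq0$, and therefore $m_j=0$. A general
fibre of $E_j$ is mapped birationally by $\psi$ onto a subvariety of a fibre
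of $\varphi$, on which $K_W$ is ample. So $P$ is big on it, which
contradicts the second part of Proposition \ref{bound}. We have proved that
$\varphi$ is small.

Now Proposition \ref{two} applies to $W$. It gives an open set $U\subset W$,
with analytic complement of codimension at least three, on which the space
and the foliation are regular. Since $W$ is canonical,
$\psi_*\OO(K_Y)=\OO(K_W)$. Using (V), the Leray sequence and the fact that
$X$ is Stein, we get
\[
H^1(U,\OO(K_U))\cong H^1(W,\OO(K_W))\hookrightarrow H^1(Y,\OO(K_Y))=0.
\]
By Proposition \ref{bott}, $\varphi$ is an isomorphism.
\end{proof}

We can now prove the main result.

\begin{teo}\label{main}
Let $\F$ be a terminal codimension one foliation on a normal germ $(X,x)$ of
any dimension $n\geq2$. Then $\F$ has a holomorphic first integral, $K_X$ is
$\Q$-Cartier, and $X$ is klt.

More precisely, there is a composite $\rho:(X',x')\to(X,x)$ of two cyclic
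covers, \'etale in codimension one, and a function $f\in\OO_{X',x'}$ with
$f(x')=0$, such that $df$ generates the conormal sheaf of the induced
foliation and:
\begin{enumerate}
\item $X'$ is Gorenstein and terminal.
\item The Cartier divisor $X'_0=\{f=0\}$ is reduced and normal, and has
canonical singularities.
\end{enumerate}
Conversely, if $(X',f)$ satisfies {\rm(1)} and {\rm(2)}, then $df$ defines a
terminal foliation.
\end{teo}

\begin{proof}
Let $X_1$ be the index one cover of $K_\F$. By Proposition \ref{ambient},
$K_{X_1}$ is $\Q$-Cartier and $X_1$ is canonical. So $K_X$ is $\Q$-Cartier
and $X$ is klt \cite[Proposition 5.20]{KM}.

Let $X'$ be the index one cover of $K_{X_1}$. It is Gorenstein and
canonical. The induced foliation $\F'$ is terminal, and both $K_{\F'}$ and
$N^*_{\F'}$ are trivial. By Proposition \ref{two}, $X'$ is smooth and $\F'$
is regular outside a set $Z$ of codimension at least three. Theorem
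\ref{frob} gives a function $f$ such that $df$ generates $N^*_{\F'}$. Its
norm is a first integral of $\F$.

The divisor $X'_0$ is Gorenstein and smooth outside $Z$, so it is reduced
and normal. Let $E$ be an exceptional divisor whose centre contains $x'$,
and put $m=\ord_E(f)$. If $m=0$, then $f$ is not constant on $E$, so
$\ord_E(df)=0$. If $m>0$, then $\ord_E(df)=m-1$. Formula (\ref{disc})
becomes
\begin{equation}\label{last}
a(E,\F')=
\begin{cases}
a(E,X')=a(E,X',X'_0), & m=0,\\
a(E,X')-m+1=a(E,X',X'_0)+1, & m>0.
\end{cases}
\end{equation}
Hence $X'$ is terminal and the pair $(X',X'_0)$ is plt. By adjunction,
$X'_0$ is klt. Being Gorenstein, it is canonical.

Conversely, assume (1) and (2). The function $f$ is constant on any divisor
of zeros of $df$ through $x'$, so such a divisor would be a multiple
component of $X'_0$. There is none, so $df$ generates the conormal sheaf and
(\ref{last}) holds. By inversion of adjunction \cite[Theorem 5.50]{KM}, the
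pair $(X',X'_0)$ is plt. Both expressions in (\ref{last}) are therefore
positive.
\end{proof}

For $n=3$, the fibre $X'_0$ is smooth or Du Val, and we recover the
description in \cite{SS}. When $X$ and $\F$ are algebraic, the covers and
modifications used in Propositions \ref{two} and \ref{ambient} can be taken
algebraic. So the first paragraph of Theorem \ref{main} also holds when
terminality is tested only on algebraic divisors, as is usual in the minimal
model program.

\begin{thebibliography}{BCHM}

\bibitem[BCR]{BCR} A. Belotto da Silva, O. Curmi, G. Rond, \emph{A proof of
A. Gabrielov's rank theorem}, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Canonical desingularization
in characteristic zero by blowing up the maximum strata of a local
invariant}, Invent. Math. 128 (1997).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
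\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem[Bo]{Bo} R. Bott, \emph{On a topological obstruction to
integrability}, Proc. Sympos. Pure Math. 16 (1970).

\bibitem[Ca]{Ca} F. Cano, \emph{Reduction of the singularities of
codimension one singular foliations in dimension three}, Ann. of Math. 160
(2004).

\bibitem[CS1]{CS1} P. Cascini, C. Spicer, \emph{MMP for co-rank one
foliations on threefolds}, Invent. Math. 225 (2021).

\bibitem[CS2]{CS2} P. Cascini, C. Spicer, \emph{MMP for smooth co-rank one
foliations}, arXiv:2610.16727.

\bibitem[CLN]{CLN} D. Cerveau, A. Lins Neto, \emph{Frobenius theorem for
foliations on singular varieties}, Bull. Braz. Math. Soc. 39 (2008).

\bibitem[Dr]{Dr} S. Druel, \emph{Codimension one foliations with numerically
trivial canonical class on singular spaces}, Duke Math. J. 170 (2021).

\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing
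theorems}, Birkh\"auser, 1992.

\bibitem[Fl]{Fl} H. Flenner, \emph{Extendability of differential forms on
non-isolated singularities}, Invent. Math. 94 (1988).

\bibitem[Fu]{Fu} O. Fujino, \emph{Minimal model program for projective
morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[Ga]{Ga} A. Gabrielov, \emph{Formal relations between analytic
functions}, Math. USSR Izv. 7 (1973).

\bibitem[GKK]{GKK} D. Greb, S. Kebekus, S. Kov\'acs, \emph{Extension
theorems for differential forms and Bogomolov--Sommese vanishing on log
canonical varieties}, Compos. Math. 146 (2010).

\bibitem[KS]{KS} S. Kebekus, C. Schnell, \emph{Extending holomorphic forms
from the regular locus of a complex space to a resolution of singularities},
J. Amer. Math. Soc. 34 (2021).

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LS]{LS} V. Le\'on, B. Sc\'ardua, \emph{Holomorphic and formal first
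integrals for foliations of codimension one on complex analytic space
germs}, arXiv:2608.06491.

\bibitem[Ma]{Ma} B. Malgrange, \emph{Frobenius avec singularit\'es, I.
Codimension un}, Publ. Math. IH\'ES 46 (1976).

\bibitem[MM]{MM} J.-F. Mattei, R. Moussu, \emph{Holonomie et int\'egrales
premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[Mc]{Mc} M. McQuillan, \emph{Canonical models of foliations}, Pure
Appl. Math. Q. 4 (2008).

\bibitem[Sc]{Sc} G. Scheja, \emph{Fortsetzungss\"atze der
komplex-analytischen Cohomologie und ihre algebraische Charakterisierung},
Math. Ann. 157 (1964).

\bibitem[Sp]{Sp} C. Spicer, \emph{Higher-dimensional foliated Mori theory},
arXiv:1709.06850.

\bibitem[SS]{SS} C. Spicer, R. Svaldi, \emph{Local and global applications
of the Minimal Model Program for co-rank one foliations on threefolds},
J. Eur. Math. Soc. 24 (2022).

\end{thebibliography}
\end{document}
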